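\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,enumitem}
\setlist[enumerate,1]{label={(\alph*)}}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cy}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[tm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\vs}{\varsigma}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Self-duality and the quantization of symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lie bialgebra, involution, obstruction, coideal subalgebra, quantum symmetric pair, reflection equation, twisted Yangian}

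\begin{abstract}
Let a Lie bialgebra carry an involution that preserves the bracket and reverses the cobracket. We prove that it has a quantization containing a coideal subalgebra that deforms the enveloping algebra of the fixed points. The Lie bialgebra is arbitrary and the construction is functorial. The cobracket need only be reversed up to a twist supported on a pointwise fixed sub-bialgebra. This extends the Etingof--Kazhdan theorem to symmetric pairs and solves the quantization problem for formal Poisson symmetric spaces.

When the involution carries a classical $r$-matrix to its transpose, we also construct a universal solution of the reflection equation. The same argument produces a universal $K$-matrix for twisted Yangians of all types. In each case, the involution identifies the quantum group with its opposite, and this forces the obstructions to vanish.
\end{abstract}

\maketitle
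\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $\kk$ be a field of characteristic zero and let $(\g,\delta)$ be a Lie bialgebra over $\kk$, possibly of infinite dimension. A \textbf{quantization} of $\g$ is a topologically free Hopf algebra $H$ over $\kk[[\hbar]]$ with $H/\hbar H = U(\g)$, such that $\hbar^{-1}(\Delta-\Delta^{op})$ induces $\delta$. Etingof and Kazhdan proved that quantizations always exist~\cite{EK1,EK2}. We study the corresponding problem for pairs.

\begin{df}
Let $H$ be a quantization of $\g$ and let $\fk\subset\g$ be a Lie subalgebra. A \textbf{quantization of $\fk$ in $H$} is a closed subalgebra $B\subset H$ such that
\begin{itemize}
\item $B\cap \hbar H=\hbar B$.
\item The image of $B$ in $U(\g)$ is $U(\fk)$.
\item $B$ is a right coideal, that is, $\Delta(B)\subset B\otimes H$.
\end{itemize}
\end{df}

An element $f\in\Lambda^2\g$ is a \textbf{twist} if the sum of the cyclic permutations of $(\delta\otimes\Id)(f)+[f_{13},f_{23}]$ vanishes. In that case,
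\[
\delta_f(x)=\delta(x)+[f,\,x\otimes1+1\otimes x]
\]
is another Lie bialgebra structure on the Lie algebra $\g$. An involution of $\g$ means a Lie algebra automorphism $\sigma$ with $\sigma^2=\Id$. We write $\fk$ and $\fp$ for its $+1$ and $-1$ eigenspaces.

\begin{df}\label{df:sym}
A \textbf{symmetric Lie bialgebra} is a Lie bialgebra $\g$ together with an involution $\sigma$, a Lie sub-bialgebra $\fm\subset\g$ contained in $\fk$, and a twist $f\in\Lambda^2\fm$, such that
\begin{equation}\label{eq:sym}
-(\sigma\otimes\sigma)\circ\delta\circ\sigma=\delta_f .
\end{equation}
It is \textbf{strict} if $\fm=0$, so that $\sigma$ simply reverses the cobracket. A morphism is a map of Lie bialgebras compatible with $\sigma,\fm$ and $f$.
\end{df}

The subalgebra $\fk$ is coisotropic, meaning $\delta(\fk)\subset\fk\wedge\g$. It is rarely a sub-bialgebra, so it cannot be quantized by applying the Etingof--Kazhdan functor.

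\begin{tm}\label{tm:main}
For every symmetric Lie bialgebra, there exist a quantization $H$ of $\g$ and a quantization $B$ of $\fk$ in $H$. The pair $(H,B)$ depends functorially on the symmetric Lie bialgebra.
\end{tm}

\begin{cy}\label{cy:main}
In the situation of Theorem~\ref{tm:main}, the left $H$-module coalgebra $H$ has a topologically free quotient whose reduction modulo $\hbar$ is $U(\g)/U(\g)\fk$. Its dual is an equivariant quantization of the formal Poisson symmetric space of $(\g,\fk)$.
\end{cy}

Theorem~\ref{tm:main} rests on a statement that applies to any quantization, however it was obtained. A \textbf{duality} of $H$ over $\sigma$ is a $\kk[[\hbar]]$-linear bijection $\tau:H\to H$ that reverses the product, preserves the coproduct, and induces $-\sigma$ on $\g$.

\begin{tm}\label{tm:sd}
If $\tau$ is a duality of $H$ over $\sigma$, then $\fk$ has exactly one $\tau$-stable quantization in $H$.
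\end{tm}

\begin{ex}\label{ex:km}
Let $\g$ be a symmetrizable Kac--Moody algebra with its standard cobracket, and let $\sigma$ be the involution attached to a Satake diagram as in~\cite[Section 2]{Ko14}. Take for $\fm$ the semisimple subalgebra given by the black nodes, and take $f=r-r_{21}$, where $r$ is the standard $r$-matrix of $\fm$. The involution fixes $\fm$ pointwise and sends all other positive roots to negative roots, so~\eqref{eq:sym} holds. These are the pairs quantized by Letzter~\cite{Le99} and Kolb~\cite{Ko14}.
\end{ex}

\begin{ex}
Some hypothesis on $H$ is needed in Theorem~\ref{tm:sd}. Let $\g$ be abelian with basis $x,y,z$, let $\delta=0$, and let $\fk$ be spanned by $x,y$. Let $H$ be the enveloping algebra for the bracket $[x,y]=\hbar z$ with $z$ central. A quantization of $\fk$ in $H$ would contain lifts $\tilde x,\tilde y$ of $x,y$, and hence the lift $\hbar^{-1}[\tilde x,\tilde y]$ of $z$. So, none exists.
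\end{ex}

\subsection{The reflection equation}
Suppose $r\in\g\otimes\g$ solves the classical Yang--Baxter equation and $r+r_{21}$ is invariant. Then $\delta(x)=[x\otimes1+1\otimes x,r]$ makes $\g$ a \textbf{quasitriangular} Lie bialgebra. If an involution $\sigma$ satisfies
\begin{equation}\label{eq:r}
(\sigma\otimes\sigma)(r)=r_{21},
\end{equation}
then $(\g,\sigma)$ is a strict symmetric Lie bialgebra. For $K\in H$, write $K_1=K\otimes1$ and $K_2=1\otimes K$.

\begin{tm}\label{tm:K}
Let $(\g,r)$ be quasitriangular and let $\sigma$ satisfy~\eqref{eq:r}. There exist a quantization $H$ of $\g$ with universal $R$-matrix $R=1+\hbar r+O(\hbar^2)$, an involutive Hopf isomorphism $\theta:H\to H^{cop}$ lifting $\sigma$, a quantization $B$ of $\fk$ in $H$, and an element $K\in1+\hbar H$, with the following properties. Put $R^\theta=(\theta\otimes\Id)(R)$.
\begin{enumerate}
\item\label{it:cop} $\Delta(K)=K_2R^\theta K_1$.
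\item\label{it:re} $R\,K_2R^\theta K_1=K_1R^\theta K_2\,R$.
\item\label{it:int} $Kb=\theta(b)K$ for all $b\in B$. Moreover,
\[
B=\{b\in H\mid K_1\,\Delta(b)=(\theta\otimes\Id)(\Delta(b))\,K_1\}.
\]
\end{enumerate}
\end{tm}

Thus $K$ is a universal $K$-matrix of the kind studied in~\cite{BK19,AV22}. It yields solutions of the reflection equation of Cherednik and Sklyanin~\cite{Ch84,Sk88}.

\begin{cy}\label{cy:re}
Let $\mathcal A$ be a unital associative $\kk$-algebra and let $r\in\mathcal A\otimes\mathcal A$ solve the classical Yang--Baxter equation. Let $s\in\mathcal A$ satisfy $s^2=1$ and $(s\otimes s)\,r\,(s\otimes s)=r_{21}$. Then there exist a solution $R=1+\hbar r+O(\hbar^2)$ of the quantum Yang--Baxter equation and an element $\mathcal K=s+O(\hbar)$ of $\mathcal A[[\hbar]]$ such that
\[
R_{21}\mathcal K_2R\,\mathcal K_1=\mathcal K_1R_{21}\mathcal K_2R .
\]
\end{cy}

\begin{ex}
Let $\g$ be a complex simple Lie algebra with Chevalley involution $\omega$, and let $\gamma:\Gamma_1\to\Gamma_2$ be a Belavin--Drinfeld triple~\cite{BD82}. Suppose an involutive diagram automorphism $\mu$ satisfies $\mu\gamma\mu=\gamma^{-1}$, and put $\sigma=\mu\omega$. Then $r\mapsto(\sigma\otimes\sigma)(r_{21})$ is an affine involution of the affine space of $r$-matrices attached to $\gamma$. It has a fixed point, to which Theorem~\ref{tm:K} applies. The Cremmer--Gervais structure on $\mathfrak{sl}_n$, given by $\gamma(\alpha_i)=\alpha_{i+1}$, is of this kind.
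\end{ex}

\begin{ex}
Let $\g$ be the Witt algebra with its usual basis $L_j$, $j\in\mathbb Z$. For $n$ odd, the tensor $r=L_0\otimes L_n-L_n\otimes L_0$ and the involution $\sigma(L_j)=(-1)^jL_j$ satisfy~\eqref{eq:r}.
\end{ex}

The argument also allows a spectral parameter. Let $\fa$ be a complex simple Lie algebra and let $\sigma$ be any involution of $\fa$, possibly the identity. Let $Y$ be the $\hbar$-adic Yangian of $\fa$, with generators $x,J(x)$ for $x\in\fa$, shift automorphisms $T_u$, and universal $R$-matrix $R(u)$. These objects are reviewed in Section~\ref{ssec:Y}. Define an automorphism $\theta$ of the algebra $Y$ and a series $R^\theta(u)$ by
\begin{equation}\label{eq:thetaY}
\theta(x)=\sigma(x),\qquad \theta(J(x))=-J(\sigma(x)),\qquad R^\theta(u)=(\theta\otimes\Id)(R(-u)).
\end{equation}

\begin{tm}\label{tm:Y}
The twisted current algebra $\fk=\{x(t)\in\fa[t]\mid\sigma(x(-t))=x(t)\}$ has a quantization $B$ in $Y$, and there exists $K(u)\in1+u^{-1}Y[[u^{-1}]]$ such that
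\begin{gather*}
\Delta(K(u))=K_2(u)R^\theta(2u)K_1(u),\qquad T_v(K(u))=K(u+v),\\
K(u)\,T_u(b)=T_u(\theta(b))\,K(u),\qquad b\in B,\\
R(u-v)K_2(v)R^\theta(u+v)K_1(u)=K_1(u)R^\theta(u+v)K_2(v)R(u-v).
\end{gather*}
The last identity holds in $(Y\otimes Y)((z^{-1}))[[v^{-1}]]$ with $z=u-v$. The coefficients of $K(u)$ lie in the Yangian over $\C[\hbar]$, so one may set $\hbar=1$.
\end{tm}

\subsection{Context}
Drinfeld classified Poisson homogeneous spaces in~\cite{Dr93}. Etingof and Kazhdan took up the problem of quantizing them in~\cite{EK3} and solved it under a splitting hypothesis. Ciccoli and Gavarini~\cite{CG06} relate quantizations of formal quotients by coisotropic subgroups to coideal subalgebras. Symmetric Lie bialgebras in the strict sense appear in the work of Fernandes~\cite{Fe94}. Belliard and Cramp\'e~\cite{BC12} proposed Manin triples with an involution as a source of coideal subalgebras and quantized examples.

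Quantum symmetric pairs have been constructed for many families. Besides~\cite{Le99,Ko14}, we mention generalized Satake diagrams~\cite{RV20}, Nichols algebras of diagonal type~\cite{KY20}, basic Lie superalgebras~\cite{SW25}, and twisted Yangians~\cite{Ol92,DMS01,GR16,BR17}. These constructions use explicit generators or an explicit $R$-matrix. As far as we know, existence for a general symmetric Lie bialgebra was open even in the strict finite dimensional case.

Universal $K$-matrices for quantum groups of finite and Kac--Moody type are due to Bao--Wang~\cite{BW18}, Balagovi\'c--Kolb~\cite{BK19} and Appel--Vlaar~\cite{AV22}. The form of the identities in Theorem~\ref{tm:K} is taken from~\cite{AV22}. The trigonometric counterpart of Theorem~\ref{tm:Y} is treated in~\cite{AV25}. Constructions of coideal subalgebras of Drinfeld doubles from Hopf pairings appear in~\cite{KY20,CLPRW}.

The method comes from Solomon's work on Fukaya $A_\infty$ algebras~\cite{So20}. There, an anti-symplectic involution makes an algebra isomorphic to its opposite. The obstructions to formality inherit a symmetry that no non-zero Hochschild class can have, so they vanish at every order. Here, an anti-Poisson involution takes the place of the anti-symplectic one. Propositions~\ref{pr:triv} and~\ref{pr:ex} take the place of Solomon's result that anti-symmetric Hochschild cocycles are exact. Parity arguments also have a history in quantum groups. They occur in Drinfeld's work on quasi-Hopf algebras~\cite{Dr90}. Closest to us, Donin and Shnider~\cite{DS95} used the involution of a symmetric space of a semisimple group to remove the obstructions to an equivariant star product on it. They keep the action of $U(\g)$ on functions undeformed, which is not an option for a general Lie bialgebra.

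We do not address coisotropic subalgebras other than those of Definition~\ref{df:sym}. Our $K$-matrices are constructed only in the strict case.

\subsection{Outline}
Section~\ref{sec:alg} sets up notation and introduces twisted dualities and odd sets. In Section~\ref{sec:inv}, we show that the involutions in the theorems above lift to dualities of suitable quantizations. This is where the theorems of Etingof--Kazhdan, Enriquez--Halbout and Drinfeld are used.

Once a duality is available, the rest of the argument is elementary. Section~\ref{sec:coh} determines how the duality acts on the groups that receive the obstructions. Section~\ref{sec:B} builds the coideal subalgebra order by order and concludes with the proofs of Theorems~\ref{tm:main} and~\ref{tm:sd}. Section~\ref{sec:K} builds the $K$-matrix and proves Theorems~\ref{tm:K} and~\ref{tm:Y}.

\section{Algebraic preliminaries}\label{sec:alg}
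\subsection{Conventions}
Maps of $\kk[[\hbar]]$-modules are $\kk[[\hbar]]$-linear unless stated otherwise, and tensor products are $\hbar$-adically completed. For a closed submodule $M\subset H$, we write $M\otimes H$ for the closure in $H\otimes H$ of the span of the elements $m\otimes x$. We denote the antipode by $S$, and the Hopf algebra $H$ with reversed coproduct by $H^{cop}$. Reduction modulo $\hbar H$ is written $x\mapsto\bar x$. Abbreviate
\[
U=U(\g),\qquad V=U(\fk),\qquad Q=U/V.
\]

A map of topologically free modules that is bijective modulo $\hbar$ is bijective. It follows that a quantization $B$ of a subalgebra of $\g$ is a direct summand of the module $H$. In particular,
\begin{equation}\label{eq:sat}
(B\otimes H)\cap\hbar(H\otimes H)=\hbar(B\otimes H).
\end{equation}

A \textbf{universal $R$-matrix} is an element $R\in1+\hbar(H\otimes H)$ such that
\begin{equation}\label{eq:R}
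R\,\Delta(x)=\Delta^{op}(x)R,\qquad(\Delta\otimes\Id)(R)=R_{13}R_{23},\qquad(\Id\otimes\Delta)(R)=R_{13}R_{12}.
\end{equation}
These identities imply $(S\otimes S)(R)=R$.

\subsection{Twisted dualities and odd sets}
\begin{df}\label{df:tw}
A \textbf{twisted duality} of $H$ over $\sigma$ is an algebra anti-automorphism $\tau$ inducing $-\sigma$ on $\g$, for which there exist a $\tau$-stable quantization $A$ of a subalgebra of $\fk$ and an element $F\in1+\hbar(A\otimes H)$ such that
\begin{equation}\label{eq:tw}
(\tau\otimes\tau)(\Delta(x))\,F=F\,\Delta(\tau(x)),\qquad x\in H.
\end{equation}
\end{df}
A duality is the case $A=\kk[[\hbar]]$ and $F=1$. We do not assume $\tau^2=\Id$. The induced anti-automorphism of $U$ is also denoted by $\tau$. It acts by $-1$ on $\fk$ and by $+1$ on $\fp$.

For a subset $N\subset H$, let $\langle N\rangle$ be the closed subalgebra it generates.

\begin{df}\label{df:odd}
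Let $\tau$ be a twisted duality. A subset $N\subset H$ is \textbf{odd} if every $b\in N$ satisfies
\[
\tau(b)+b\in\hbar\langle N\rangle,\qquad\Delta(b)-b\otimes1-1\otimes b\in\hbar(\langle N\rangle\otimes H).
\]
\end{df}

\begin{lm}\label{lm:odd}
If $A$ is a $\tau$-stable quantization of a subalgebra $\fm\subset\fk$, then $N_A=\{a\in A\mid\bar a\in\fm\}$ is odd and $\langle N_A\rangle=A$.
\end{lm}
\begin{proof}
The closed subalgebra $\langle N_A\rangle\subset A$ surjects onto $A/\hbar A=U(\fm)$, so it equals $A$. For $b\in N_A$, the two expressions in Definition~\ref{df:odd} belong to $A$ and $A\otimes H$ respectively, and both are divisible by $\hbar$. Now use $A\cap\hbar H=\hbar A$ and~\eqref{eq:sat}.
\end{proof}

\subsection{The unitary antipode}
We will need the following standard modification of the antipode. The Hopf automorphism $S^2$ is congruent to $\Id$ modulo $\hbar$. So, $\ell=\log S^2$ converges and is both a derivation and a coderivation. The \textbf{unitary antipode} is
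\[
\vs=S\circ\exp(-\ell/2).
\]

\begin{lm}\label{lm:ua}
The map $\vs$ reverses the product and the coproduct, reduces to the antipode of $U$, and satisfies $\vs^2=\Id$. It commutes with every Hopf isomorphism $\theta:H\to H^{cop}$. For every universal $R$-matrix, $(\vs\otimes\vs)(R)=R$.
\end{lm}
\begin{proof}
The first sentence holds because $\exp(-\ell/2)$ is a Hopf automorphism that commutes with $S$ and has square $S^{-2}$. The antipode of $H^{cop}$ is $S^{-1}$, so $\theta S\theta^{-1}=S^{-1}$. Hence, $\theta\vs\theta^{-1}=S^{-1}\exp(\ell/2)=\vs$. Finally, $S^2\otimes S^2$ fixes $R$, so its logarithm $\ell\otimes\Id+\Id\otimes\ell$ kills $R$. Therefore, $(\vs\otimes\vs)(R)=(S\otimes S)(R)=R$.
\end{proof}

\section{Involutions and opposites}\label{sec:inv}
\subsection{General Lie bialgebras}
Write $\g^{cop}=(\g,-\delta)$ and $\g_f=(\g,\delta_f)$. For a Drinfeld twist $F$ of $H$, write $H^F$ for the algebra $H$ with coproduct $F\Delta(\cdot)F^{-1}$. The functor in the next theorem is that of Etingof--Kazhdan~\cite{EK1,EK2} for an even associator. Such associators exist over $\mathbb Q$ by~\cite{Dr91}. The two listed properties are the compatibilities with coopposites and with twists proved by Enriquez--Halbout~\cite{EH10}.

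\begin{tm}\label{tm:EH}
There is a functor $\cQ$ that assigns to each Lie bialgebra $\g$ a quantization $\cQ(\g)$, reduces modulo $\hbar$ to the enveloping algebra functor, and has the following properties.
\begin{enumerate}
\item There is a Hopf isomorphism $i:\cQ(\g)^{cop}\to\cQ(\g^{cop})$, natural in $\g$ and congruent to $\Id$ modulo $\hbar$.
\item For each twist $f$ of $\g$, there are a Drinfeld twist $F\in1+\hbar\,\cQ(\g)^{\otimes2}$ and a Hopf isomorphism $j:\cQ(\g_f)\to\cQ(\g)^F$ congruent to $\Id$ modulo $\hbar$. Both are natural in $(\g,f)$.
\end{enumerate}
\end{tm}

\begin{pr}\label{pr:dual}
If $\g$ is a symmetric Lie bialgebra, then $H=\cQ(\g)$ has a twisted duality $\tau$ over $\sigma$. It is natural with respect to morphisms of symmetric Lie bialgebras.
\end{pr}
\begin{proof}
Equation~\eqref{eq:sym} says that $\sigma:\g^{cop}\to\g_f$ is an isomorphism of Lie bialgebras. Thus,
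\[
\theta=j\circ\cQ(\sigma)\circ i:H^{cop}\to H^F
\]
is a Hopf isomorphism lifting $\sigma$. Put $\tau=\theta\circ S$. This is a natural algebra anti-automorphism inducing $-\sigma$ on $\g$, and
\[
(\tau\otimes\tau)(\Delta(x))=(\theta\otimes\theta)(\Delta^{op}(S(x)))=F\,\Delta(\tau(x))\,F^{-1}.
\]
The map $\cQ(\fm)\to H$ is injective modulo $\hbar$, so its image $A$ is a quantization of $\fm$ in $H$. The inclusion $\fm\subset\g$ is a morphism of symmetric Lie bialgebras, where $\fm$ carries the identity involution and the twist $f$. By naturality, $\tau(A)=A$ and $F\in1+\hbar(A\otimes A)$.
\end{proof}

\subsection{Quasitriangular Lie bialgebras}
We recall the construction of~\cite[Sections 3, 5 and 6]{EK1}. Let $\g_+$ and $\g_-$ be the smallest subspaces of $\g$ such that $r\in\g_+\otimes\g_-$. They are finite dimensional subalgebras, and $r$ puts them in duality. The space $\fd=\g_+\oplus\g_-$ has a unique Lie bracket that extends the brackets of $\g_\pm$ and makes $(\fd,\g_+,\g_-)$ a Manin triple for the resulting symmetric form. The sum of the inclusions is a homomorphism $\fd\to\g$.

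Let $\Omega$ be the Casimir tensor of $\fd$ and let $\Phi$ be a Drinfeld associator. Consider the braided category of $\fd$-modules with associativity constraint $\Phi$ and with braiding the flip composed with $e^{\hbar\Omega/2}$. Braiding the two middle factors gives a morphism
\[
c:(M_1\otimes M_2)\otimes(M_3\otimes M_4)\to(M_1\otimes M_3)\otimes(M_2\otimes M_4).
\]
Let $M_\pm$ be the $\fd$-module induced from the trivial $\g_\pm$-module, with generator $1_\pm$. Then $M_+\otimes M_-$ is free over $U(\fd)$ on $1_+\otimes1_-$. Define $\mathcal J\in U(\fd)^{\otimes2}[[\hbar]]$ by
\begin{equation}\label{eq:J}
c(1_+\otimes1_+\otimes1_-\otimes1_-)=\mathcal J\cdot\bigl((1_+\otimes1_-)\otimes(1_+\otimes1_-)\bigr).
\end{equation}
Use the same letters for the images of $\mathcal J$ and $\Omega$ in $U^{\otimes2}[[\hbar]]$, and write $\Delta_0$ for the usual coproduct of $U$. Etingof and Kazhdan show that
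\begin{equation}\label{eq:EK}
H=U[[\hbar]],\qquad\Delta=\mathcal J^{-1}\Delta_0(\cdot)\mathcal J,\qquad R=\mathcal J_{21}^{-1}e^{\hbar\Omega/2}\mathcal J,
\end{equation}
is a quantization of $\g$ with universal $R$-matrix $R=1+\hbar r+O(\hbar^2)$.

\begin{pr}\label{pr:dualR}
Assume~\eqref{eq:r}, and let $\theta$ be the automorphism of the algebra $H=U[[\hbar]]$ induced by $\sigma$. Then $\theta:H\to H^{cop}$ is a Hopf isomorphism and $(\theta\otimes\theta)(R)=R_{21}$.
\end{pr}
\begin{proof}
Let $w$ be the linear map that reverses the order of four tensor factors. Since $\Phi_{321}=\Phi^{-1}$ and $\Omega_{21}=\Omega$, conjugation by $w$ takes associativity morphisms to inverse associativity morphisms, and takes braidings to braidings. By Mac Lane's coherence theorem, it takes the morphism $c$ for $(M_1,M_2,M_3,M_4)$ to the morphism $c$ for $(M_4,M_3,M_2,M_1)$. Applying $w$ to~\eqref{eq:J} and using the cocommutativity of $U(\fd)$, we get
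\[
c(1_-\otimes1_-\otimes1_+\otimes1_+)=\mathcal J_{21}\cdot\bigl((1_-\otimes1_+)\otimes(1_-\otimes1_+)\bigr).
\]
So, the element attached to the Manin triple $(\fd,\g_-,\g_+)$ is $\mathcal J_{21}$.

By~\eqref{eq:r}, the involution $\sigma$ interchanges $\g_+$ and $\g_-$ and induces an isomorphism of Manin triples $(\fd,\g_+,\g_-)\to(\fd,\g_-,\g_+)$ compatible with the map $\fd\to\g$. Therefore, $(\theta\otimes\theta)(\mathcal J)=\mathcal J_{21}$ and $(\theta\otimes\theta)(\Omega)=\Omega$. Both claims now follow from~\eqref{eq:EK}.
\end{proof}

\subsection{Yangians}\label{ssec:Y}
Here, $\kk=\C$ and $\Omega$ is the Casimir tensor of the simple Lie algebra $\fa$. The Yangian $Y^{gr}$ of~\cite{Dr85} is a graded Hopf algebra over $\C[\hbar]$. It is generated by $\fa$ in degree $0$ and a copy $J(\fa)$ of the adjoint representation in degree $1$, with $\deg\hbar=1$. There are two further families of relations. Each equates a Lie polynomial in the generators with $\hbar^2$ times a symmetrized cubic polynomial, whose coefficients are built from the bracket and the Killing form. The two sides have degrees $2$ and $0$ in $J$ for the first family, and $3$ and $1$ for the second. Elements of $\fa$ are primitive, and
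\begin{equation}\label{eq:DJ}
\Delta(J(x))=J(x)\otimes1+1\otimes J(x)+\tfrac{\hbar}{2}[x\otimes1,\Omega].
\end{equation}
The $\hbar$-adic completion $Y$ of $Y^{gr}$ is a quantization of $\g=\fa[t]$, in which $J(x)$ lifts $xt$. The formulas $T_u(x)=x$ and $T_u(J(x))=J(x)+ux$ define Hopf automorphisms.

We state Drinfeld's theorem on the $R$-matrix~\cite[Theorem 3]{Dr85} in homogeneous form. A full proof appears in~\cite{GTW21}.

\begin{tm}\label{tm:Dr}
There is a unique series $R(u)=1+\sum_{n\geq1}R_nu^{-n}$, with $R_n\in Y^{gr}\otimes Y^{gr}$ of degree $n$, that satisfies the last two identities of~\eqref{eq:R} and
\begin{equation}\label{eq:Ru}
R(u)\,(T_u\otimes\Id)(\Delta(y))=(T_u\otimes\Id)(\Delta^{op}(y))\,R(u),\qquad y\in Y^{gr}.
\end{equation}
Moreover, $R(u)\equiv1\pmod\hbar$, and
\[
R(-u)^{-1}=R_{21}(u),\qquad(T_v\otimes T_w)(R(u))=R(u+v-w).
\]
\end{tm}

\begin{pr}\label{pr:dualY}
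Formula~\eqref{eq:thetaY} defines an algebra automorphism $\theta$ of $Y$. The formulas $\vs(x)=-x$ and $\vs(J(x))=-J(x)$ define an algebra anti-automorphism. These two maps commute, square to the identity, and reverse the coproduct. Furthermore,
\[
\vs T_u=T_u\vs,\qquad\theta T_u=T_{-u}\theta,\qquad(\vs\otimes\vs)(R(u))=R(u),\qquad(\theta\otimes\theta)(R(u))=R_{21}(u).
\]
\end{pr}
\begin{proof}
The relations are invariant under automorphisms of $\fa$, and the substitution $J\mapsto-J$ multiplies both sides of each relation by the same sign. So, $\theta$ is well defined. An anti-automorphism that negates all generators negates both Lie polynomials and symmetrized cubic polynomials. So, $\vs$ is well defined. The tensor $[x\otimes1,\Omega]$ belongs to $\Lambda^2\fa$, so~\eqref{eq:DJ} shows that both maps reverse the coproduct. The other claims not involving $R(u)$ are clear on generators.

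Apply $\vs$ in every tensor factor to the identities that characterize $R(u)$. Since $\vs$ reverses both product and coproduct, we find that $(\vs\otimes\vs)(R(u))$ satisfies the same identities. Applying $\theta$ instead, we find that $(\theta\otimes\theta)(R(-u))^{-1}$ satisfies them. By uniqueness, both series equal $R(u)$. Finally, use $R(-u)^{-1}=R_{21}(u)$.
\end{proof}

\section{Cohomology of comodules}\label{sec:coh}
The deformation parameter plays no role in this section. We identify the coalgebra $U$ with $\Sym(\g)=\Sym(\fk)\otimes\Sym(\fp)$ by symmetrization. Then $V=\Sym(\fk)\otimes1$. A symmetrized product is unchanged when its factors are reversed, so $\tau$ becomes the map $\Sym(-\Id_\fk)\otimes\Id$.

\subsection{The action of the duality}
For a right $U$-comodule $(M,\rho)$, put
\[
H^0(M)=\{m\in M\mid\rho(m)=m\otimes1\}.
\]
The derived functors $H^i(M)$ are computed by the cobar complex $M\otimes U^{\otimes\bullet}$. They vanish on cofree comodules for $i>0$.

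A \textbf{$\tau$-comodule} is a comodule with a linear endomorphism, again denoted by $\tau$, such that $\rho\circ\tau=(\tau\otimes\tau)\circ\rho$. In that case, $\tau$ acts diagonally on the cobar complex and thus on $H^i(M)$. The action commutes with the maps in long exact sequences. Consequently, it can be computed from any resolution by acyclic $\tau$-comodules. The spaces $U$, $V$ and $Q$ are $\tau$-comodules.

\begin{pr}\label{pr:triv}
For all $i\geq0$, the map $\tau$ acts on $H^i(Q)$ as the identity.
\end{pr}
\begin{proof}
Choose a cofree resolution $I^\bullet$ of the trivial $\Sym(\fp)$-comodule $\kk$. Then $\Sym(\fk)\otimes I^\bullet$ is a resolution of $V$ by cofree $U$-comodules. The map $\Sym(-\Id_\fk)\otimes\Id$ makes it a resolution by $\tau$-comodules. The space $H^0(\Sym(\fk)\otimes I^j)$ is contained in $1\otimes I^j$, on which $\tau$ is the identity. So, $\tau$ acts as the identity on $H^*(V)$.

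The comodule $U$ is cofree and $H^0(V)=H^0(U)=\kk$. Hence, the sequence $0\to V\to U\to Q\to0$ gives $\tau$-equivariant isomorphisms $H^i(Q)\simeq H^{i+1}(V)$ for $i\geq0$.
\end{proof}

\subsection{Self-dual cocycles}
For $v\in U$, put $dv=\Delta(v)-v\otimes1-1\otimes v$. The kernel of $d$ is $\g$. An element $\eta\in U\otimes U$ is a \textbf{cocycle} if
\[
(\Delta\otimes\Id)(\eta)+\eta\otimes1=(\Id\otimes\Delta)(\eta)+1\otimes\eta.
\]
It is \textbf{self-dual} if $(S\otimes S)(\eta_{21})=\eta$.

\begin{pr}\label{pr:ex}
For every self-dual cocycle $\eta$, there is a unique $v\in U$ with $dv=\eta$ and $S(v)=v$.
\end{pr}
\begin{proof}
By the coalgebra version of the Hochschild--Kostant--Rosenberg theorem, every cocycle has the form $\eta=\lambda+dv_0$ with $\lambda\in\Lambda^2\g$ and $v_0\in U$. See~\cite[Proposition 2.2]{Dr90}. The operation $\eta\mapsto(S\otimes S)(\eta_{21})$ sends $\lambda$ to $-\lambda$ and sends $dv_0$ to $dS(v_0)$. Averaging, we obtain $\eta=dv$ for $v=\frac12(v_0+S(v_0))$. Two solutions differ by an $S$-invariant element of $\g$, which must be zero.
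\end{proof}

\section{Coideal subalgebras}\label{sec:B}
Throughout this section, $\tau$ is a twisted duality of $H$ over $\sigma$, with $A$ and $F$ as in Definition~\ref{df:tw}. We obtain $B$ as the intersection of a decreasing sequence of subalgebras of $H$, which turn out to be the subalgebras $B+\hbar^nH$.

\subsection{Obstruction theory}
\begin{df}\label{df:app}
Let $n\geq1$. An \textbf{approximation of order $n$} is a subalgebra $W\subset H$ with the following properties.
\begin{enumerate}
\item\label{it:split} There is a decomposition of modules $H=V'\oplus Q'$ such that $V'$ reduces to $V$ and $W=V'\oplus\hbar^nQ'$.
\item\label{it:stab} $\Delta(W)\subset W\otimes H$ and $\tau(W)\subset W$.
\item\label{it:all} $W$ contains every odd subset of $H$.
\end{enumerate}
\end{df}

\begin{lm}\label{lm:one}
The preimage of $V$ in $H$ is an approximation of order $1$.
\end{lm}
\begin{proof}
Properties~\ref{it:split} and~\ref{it:stab} hold because $V$ is a $\tau$-stable Hopf subalgebra of $U$. If $b$ belongs to an odd set, then $\bar b$ is primitive and $\tau(\bar b)=-\bar b$. So, $\bar b\in\fk$.
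\end{proof}

Fix an approximation $W$ of order $n$, and consider the $\kk$-algebra
\[
E=W/\hbar W.
\]
By~\ref{it:split}, we have $W\otimes H=(V'\otimes H)\oplus\hbar^n(Q'\otimes H)$, and therefore
\[
(W\otimes H)/\hbar(W\otimes H)=E\otimes U.
\]
Thus, $\Delta$ induces a coaction $\rho:E\to E\otimes U$, which is an algebra homomorphism. Likewise, $\tau$ induces an anti-homomorphism $E\to E$. Reduction modulo $\hbar H$ gives an algebra homomorphism $\pi:E\to V$.

\begin{lm}\label{lm:ses}
The algebra $E$ is a $\tau$-comodule, and there is an exact sequence of $\tau$-comodules
\[
0\longrightarrow Q\longrightarrow E\overset{\pi}{\longrightarrow}V\longrightarrow0 .
\]
\end{lm}
\begin{proof}
Lemma~\ref{lm:odd} and property~\ref{it:all} give $A\subset W$, so $F\in1+\hbar(W\otimes H)$. Reducing~\eqref{eq:tw} modulo $\hbar(W\otimes H)$ shows that $E$ is a $\tau$-comodule.

Multiplication by $\hbar^n$ maps $H$ to $W$ and is compatible with $\Delta$ and $\tau$. Since $n\geq1$, it maps $V'+\hbar H$ into $\hbar W$. So, it induces a map of $\tau$-comodules $Q\to E$. Exactness can be read off from the decomposition
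\begin{equation}\label{eq:E}
E=V'/\hbar V'\;\oplus\;\hbar^nQ'/\hbar^{n+1}Q'.\qedhere
\end{equation}
\end{proof}

Define
\[
P=\{e\in E\mid\rho(e)=e\otimes1+1\otimes\pi(e)\},\qquad P^-=\{e\in P\mid\tau(e)=-e\}.
\]
The next lemma is the step in which the obstruction vanishes.

\begin{lm}\label{lm:key}
The space $P^-$ is closed under commutators, and $\pi:P^-\to\fk$ is an isomorphism of Lie algebras.
\end{lm}
\begin{proof}
Suppose $\rho(e)=e\otimes1+1\otimes x$ for some $x\in U$. Applying $\varepsilon\pi\otimes\Id$, where $\varepsilon$ is the counit, gives $x=\pi(e)-\varepsilon(\pi(e))$. It follows that the projection $P\to H^0(E/\kk1)$ is an isomorphism. In the same way, $\fk\simeq H^0(V/\kk1)$. Lemma~\ref{lm:ses} gives an exact sequence $0\to Q\to E/\kk1\to V/\kk1\to0$, and hence a $\tau$-equivariant exact sequence
\[
0\longrightarrow H^0(Q)\longrightarrow P\overset{\pi}{\longrightarrow}\fk\overset{o}{\longrightarrow}H^1(Q).
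\]
The map $\tau$ acts by $-1$ on $\fk$. By Proposition~\ref{pr:triv}, it acts by $+1$ on $H^0(Q)$ and $H^1(Q)$. Therefore, the obstruction $o$ is zero. Moreover, $(\tau-1)(\tau+1)=0$ on $P$, so $P=H^0(Q)\oplus P^-$. This proves that $\pi:P^-\to\fk$ is bijective.

Since $\rho$ and $\pi$ are algebra homomorphisms, $P$ is closed under commutators. For $e,e'\in P^-$, we have
\[
\tau([e,e'])=[\tau(e'),\tau(e)]=-[e,e'].\qedhere
\]
\end{proof}

\begin{pr}\label{pr:step}
Let $W=V'\oplus\hbar^nQ'$ be an approximation of order $n$. There is a linear map $\varphi:V'\to Q'$ such that, with $V''=\{v+\hbar^n\varphi(v)\mid v\in V'\}$, the module $W'=V''\oplus\hbar^{n+1}Q'$ is an approximation of order $n+1$.
\end{pr}
\begin{proof}
By Lemma~\ref{lm:key}, the inverse of $\pi:P^-\to\fk$ extends to an algebra homomorphism $s:V\to E$. We have
\begin{equation}\label{eq:s}
\pi\circ s=\Id,\qquad\rho\circ s=(s\otimes\Id)\circ\Delta,\qquad\tau\circ s=s\circ\tau.
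\end{equation}
Indeed, each identity compares two homomorphisms, or two anti-homomorphisms, that agree on $\fk$.

Let $W'\subset W$ be the preimage of the subalgebra $s(V)\subset E$. In the decomposition~\eqref{eq:E}, the subspace $s(V)$ is the graph of a linear map $V\to Q$. Lift this map to $\varphi:V'\to Q'$. Then $H=V''\oplus Q'$ and $W=V''\oplus\hbar^nQ'$, so
\[
W'=V''+\hbar W=V''\oplus\hbar^{n+1}Q'.
\]
This is property~\ref{it:split} of Definition~\ref{df:app}. It also shows that $W'\otimes H$ is the preimage of $s(V)\otimes U$ in $W\otimes H$. Hence, property~\ref{it:stab} follows from~\eqref{eq:s}.

Finally, let $N$ be odd. Then $\langle N\rangle\subset W$, because $W$ is a closed subalgebra containing $N$. By Definition~\ref{df:odd}, the class in $E$ of any $b\in N$ lies in $P^-=s(\fk)$. So, $N\subset W'$, which is property~\ref{it:all}.
\end{proof}

\subsection{Self-dual quantizations}
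\begin{tm}\label{tm:B}
Let $\tau$ be a twisted duality of $H$ over $\sigma$. Then $\fk$ has a unique $\tau$-stable quantization $B$ in $H$. It contains every odd subset of $H$.
\end{tm}
\begin{proof}
Lemma~\ref{lm:one} and Proposition~\ref{pr:step} give approximations $W_n=V'_n\oplus\hbar^nQ'$ of all orders, with the same $Q'$. Write $V'_n$ as the graph of a map $\psi_n:V'_1\to\hbar Q'$. By construction, $\psi_{n+1}\equiv\psi_n\pmod{\hbar^n}$. Let $B$ be the graph of $\lim_n\psi_n$. Then $B$ reduces to $V$, and
\[
H=B\oplus Q',\qquad W_n=B\oplus\hbar^nQ'.
\]
Consequently, $B=\bigcap_nW_n$ and $B\otimes H=\bigcap_n(W_n\otimes H)$. So, $B$ is a quantization of $\fk$ that contains every odd set and satisfies $\tau(B)\subset B$. Equality holds because $\tau$ is bijective on $B/\hbar B$.

Let $B'$ be another $\tau$-stable quantization of $\fk$. By Lemma~\ref{lm:odd}, it is generated by an odd set, so $B'\subset B$. The inclusion is bijective modulo $\hbar$, and thus $B'=B$.
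\end{proof}

The last assertion of Theorem~\ref{tm:B} makes it easy to recognize elements of $B$.

\begin{ex}
Let $H$ be a Drinfeld--Jimbo quantum group, with generators normalized by $\Delta(e_i)=e_i\otimes1+k_i\otimes e_i$ and $\Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i$. It has a duality over the Chevalley involution that fixes the Cartan subalgebra and interchanges $f_i$ and $e_ik_i^{-1}$. Letzter's generators $b_i=f_i-e_ik_i^{-1}$ satisfy $\tau(b_i)=-b_i$ and $\Delta(b_i)=b_i\otimes k_i^{-1}+1\otimes b_i$. So, they form an odd set and belong to $B$.
\end{ex}

\begin{ex}
Let $H=Y$ and $\tau=\vs\theta$, with $\vs,\theta$ as in Proposition~\ref{pr:dualY}. Let $\fa^\pm$ be the eigenspaces of $\sigma$. Let $\Omega^+$ be the component of $\Omega$ in $\fa^+\otimes\fa^+$, and let $C$ be its image in $U(\fa^+)$. For $y\in\fa^-$, put $b_y=J(y)-\frac\hbar4[y,C]$. Then $\tau(b_y)=-b_y$, and~\eqref{eq:DJ} gives
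\[
\Delta(b_y)=b_y\otimes1+1\otimes b_y-\hbar[1\otimes y,\Omega^+].
\]
Thus, $\fa^+$ and the elements $b_y$ together form an odd set. These are the twisted Yangian generators of~\cite{DMS01}, written for a right coideal.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{tm:sd}]
This is the untwisted case of Theorem~\ref{tm:B}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
Apply Theorem~\ref{tm:B} to the twisted duality of Proposition~\ref{pr:dual}. A morphism of symmetric Lie bialgebras induces a Hopf homomorphism $H\to H'$ that intertwines the twisted dualities. It therefore takes the odd set $N_B$ of Lemma~\ref{lm:odd} to an odd set. So, it takes $B=\langle N_B\rangle$ into $B'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy:main}]
Let $B^+$ be the kernel of the counit on $B$, and let $I$ be the closure of $HB^+$. We have $\Delta(B^+)\subset B^+\otimes H+1\otimes B^+$, so the left ideal $I$ is a coideal and $H/I$ is an $H$-module coalgebra. By the Poincar\'e--Birkhoff--Witt theorem, multiplication $\Sym(\fp)\otimes V\to U$ is bijective. So, any lift of $\Sym(\fp)$ to $H$ gives an isomorphism of right $B$-modules $\Sym(\fp)[[\hbar]]\otimes B\to H$. Hence, $H/I\simeq\Sym(\fp)[[\hbar]]$ is topologically free with reduction $U/U\fk$. Its dual is an $H$-stable subalgebra of the dual of $H$. So, the Poisson bracket it induces on $(U/U\fk)^*$ is the restriction of the Poisson--Lie bracket on $U^*$.
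\end{proof}

\section{Universal $K$-matrices}\label{sec:K}
\subsection{The abstract setting}
We treat two situations at once. For a topologically free module $M=M_0[[\hbar]]$, let $\widetilde M$ stand either always for $M$, or always for $M_0((u^{-1}))[[\hbar]]$. Linear maps extend from $M$ to $\widetilde M$ coefficient by coefficient.

Fix a map $\vs:H\to H$ that reverses product and coproduct, reduces to the antipode of $U$, and satisfies $\vs^2=\Id$. Fix also $\cR\in1+\hbar\,\widetilde{H\otimes H}$ such that
\begin{equation}\label{eq:cR}
(\Delta\otimes\Id)(\cR)=\cR_{23}\cR_{13},\qquad(\Id\otimes\Delta)(\cR)=\cR_{13}\cR_{12},\qquad(\vs\otimes\vs)(\cR_{21})=\cR.
\end{equation}

\begin{pr}\label{pr:K}
There is a unique $K\in1+\hbar\widetilde H$ such that $\vs(K)=K$ and $\Delta(K)=K_2\cR K_1$.
\end{pr}
\begin{proof}
Suppose $K\in1+\hbar\widetilde H$ is $\vs$-invariant and
\begin{equation}\label{eq:eta}
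\Delta(K)\equiv K_2\cR K_1+\hbar^n\eta\pmod{\hbar^{n+1}}
\end{equation}
for some $n\geq1$ and some $\eta$ with coefficients in $U\otimes U$. For $n=1$, we may take $K=1$. Modulo $\hbar^{n+1}$, equations~\eqref{eq:cR} and~\eqref{eq:eta} give
\begin{align*}
(\Delta\otimes\Id)(\Delta(K))&\equiv K_3\cR_{23}\cR_{13}K_2\cR_{12}K_1+\hbar^n\bigl((\Delta\otimes\Id)(\eta)+\eta\otimes1\bigr),\\
(\Id\otimes\Delta)(\Delta(K))&\equiv K_3\cR_{23}K_2\cR_{13}\cR_{12}K_1+\hbar^n\bigl((\Id\otimes\Delta)(\eta)+1\otimes\eta\bigr).
\end{align*}
Since $K_2$ commutes with $\cR_{13}$, the coefficients of $\eta$ are cocycles. The anti-automorphism $X\mapsto(\vs\otimes\vs)(X_{21})$ fixes $\Delta(K)$ and $\cR$, and it interchanges $K_1$ and $K_2$. So, it fixes $K_2\cR K_1$, and the coefficients of $\eta$ are self-dual.

Proposition~\ref{pr:ex}, applied to each coefficient, gives an $S$-invariant $v$ with $dv=\eta$. By averaging, lift $v$ to a $\vs$-invariant $\tilde v\in\widetilde H$. Then $K-\hbar^n\tilde v$ solves the equation modulo $\hbar^{n+1}$. Passing to the limit proves existence.

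If two solutions agree modulo $\hbar^n$, their difference is congruent modulo $\hbar^{n+1}$ to $\hbar^nv$ with $dv=0$ and $S(v)=v$. So, $v=0$, and uniqueness follows by induction.
\end{proof}

Now, let $\theta:H\to H^{cop}$ be a Hopf isomorphism that lifts $\sigma$, commutes with $\vs$, and satisfies $\theta^2=\Id$. Then $\tau=\vs\theta$ is a duality over $\sigma$. Let $B$ be the $\tau$-stable quantization of $\fk$. Let $T:H\to\widetilde H$ be an algebra homomorphism such that $\Delta T=(T\otimes T)\Delta$ and $\vs T=T\vs$. Assume that
\begin{equation}\label{eq:cRint}
\cR\cdot(T\theta\otimes T)(\Delta(x))=(T\theta\otimes T)(\Delta^{op}(x))\cdot\cR,\qquad x\in H.
\end{equation}

\begin{pr}\label{pr:int}
The element $K$ of Proposition~\ref{pr:K} satisfies $K\,T(b)=T(\theta(b))\,K$ for all $b\in B$.
\end{pr}
\begin{proof}
Put $D(b)=K\,T(b)-T(\theta(b))\,K$. We record three identities. First,
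\begin{equation}\label{eq:D1}
D(bb')=D(b)\,T(b')+T(\theta(b))\,D(b').
\end{equation}
Second, since $\vs(K)=K$, $\vs\theta=\tau$ and $\vs=\theta\tau$,
\begin{equation}\label{eq:D2}
\vs(D(b))=-D(\tau(b)).
\end{equation}
Third, write $\Delta(b)=b_{(1)}\otimes b_{(2)}$ with $b_{(1)}\in B$. By~\eqref{eq:cRint},
\begin{align*}
\Delta(K\,T(b))&=K_2\cR\bigl(Db_{(1)}\otimes Tb_{(2)}\bigr)+K_2\cR\bigl(T\theta b_{(1)}\otimes Tb_{(2)}\bigr)K_1\\
&=K_2\cR\bigl(Db_{(1)}\otimes Tb_{(2)}\bigr)+K_2\bigl(T\theta b_{(2)}\otimes Tb_{(1)}\bigr)\cR K_1.
\end{align*}
Subtracting $\Delta(T(\theta(b))K)=(T\theta b_{(2)}\otimes T\theta b_{(1)})K_2\cR K_1$, we obtain
\begin{equation}\label{eq:D3}
\Delta(D(b))=K_2\cR\bigl(Db_{(1)}\otimes Tb_{(2)}\bigr)+\bigl(T\theta b_{(2)}\otimes Db_{(1)}\bigr)\cR K_1.
\end{equation}

We show by induction that $D(B)\subset\hbar^n\widetilde H$ for all $n\geq0$. Assume this for $n$, and let $D_n$ be the map on $V=B/\hbar B$ obtained by reducing $\hbar^{-n}D$ modulo $\hbar$. We have $D_n(1)=0$. For $x\in\fk$, equation~\eqref{eq:D3} shows that $D_n(x)$ is primitive, so $S(D_n(x))=-D_n(x)$. On the other hand, equation~\eqref{eq:D2} and $\tau(x)=-x$ give $S(D_n(x))=D_n(x)$. Hence, $D_n$ vanishes on $\fk$. By~\eqref{eq:D1}, it vanishes on $V$, which completes the induction.
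\end{proof}

\subsection{Constant solutions}
\begin{proof}[Proof of Theorem~\ref{tm:K}]
Take $H,R,\theta$ from Proposition~\ref{pr:dualR}, and let $\vs$ be the unitary antipode. By Lemma~\ref{lm:ua}, it commutes with $\theta$, and $\vs\otimes\vs$ fixes $R$. Take $\widetilde H=H$, $T=\Id$ and $\cR=R^\theta$. We have
\[
\cR_{21}=(\Id\otimes\theta)(R_{21})=(\Id\otimes\theta)(\theta\otimes\theta)(R)=\cR.
\]
This gives the third identity of~\eqref{eq:cR}. The first two identities and~\eqref{eq:cRint} follow from~\eqref{eq:R}, because $\theta$ preserves the product and reverses the coproduct. Proposition~\ref{pr:K} now provides $K$ satisfying~\ref{it:cop}. Substituting~\ref{it:cop} into $R\Delta(K)=\Delta^{op}(K)R$ and using $\cR_{21}=\cR$ gives~\ref{it:re}. Proposition~\ref{pr:int} gives the first claim of~\ref{it:int}.

Let $B'$ be the set described in the second claim. It contains $B$, since $\Delta(B)\subset B\otimes H$. It also satisfies $B'\cap\hbar H=\hbar B'$. If $b\in B'$, then $(\sigma\otimes\Id)(\Delta(\bar b))=\Delta(\bar b)$. So, the polynomial $\bar b\in\Sym(\g)$ and all its derivatives are $\sigma$-invariant. But the derivative of a $\sigma$-invariant polynomial with respect to a variable in $\fp$ is anti-invariant. These derivatives therefore vanish, and $\bar b\in V$. Thus, $B'=B+\hbar B'$, which implies $B'=B$.
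\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy:re}]
By~\cite[Section 5]{EK1}, the tensor factors of $r$ span a Lie subalgebra $\g=\g_++\g_-$ of $\mathcal A$, and $(\g,r)$ is quasitriangular. Conjugation by $s$ restricts to an involution $\sigma$ of $\g$ satisfying~\eqref{eq:r}. Let $R$ and $K$ be the images of the elements constructed above under the homomorphism $H=U[[\hbar]]\to\mathcal A[[\hbar]]$. Then $R$ solves the quantum Yang--Baxter equation, and
\[
R^\theta=s_1Rs_1=s_2R_{21}s_2,\qquad R\,s_1s_2=s_1s_2R_{21}.
\]
Put $\mathcal K=sK$. The two sides of Theorem~\ref{tm:K}\ref{it:re} become $s_1s_2R_{21}\mathcal K_2R\,\mathcal K_1$ and $s_1s_2\mathcal K_1R_{21}\mathcal K_2R$.
\end{proof}

\subsection{Solutions with spectral parameter}
\begin{proof}[Proof of Theorem~\ref{tm:Y}]
Take $H=Y$, with $\theta$ and $\vs$ as in Proposition~\ref{pr:dualY}. The map $\theta$ lifts the involution $x(t)\mapsto\sigma(x(-t))$ of $\fa[t]$. So, Theorem~\ref{tm:sd} applied to $\tau=\vs\theta$ provides $B$. Proposition~\ref{pr:dualY} and Theorem~\ref{tm:Dr} give
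\begin{equation}\label{eq:Rth}
R^\theta_{21}(u)=R^\theta(u)=(\vs\otimes\vs)(R^\theta(u)),\qquad(T_v\otimes T_w)(R^\theta(u))=R^\theta(u+v+w).
\end{equation}

Work with Laurent series, and take $T=T_u$ and $\cR=R^\theta(2u)$. The identities~\eqref{eq:cR} follow from~\eqref{eq:Rth} and the coproduct identities for $R(u)$. To check~\eqref{eq:cRint}, write~\eqref{eq:Ru} with $-2u$ in place of $u$ and with $y=T_u(x)$. The result is
\[
R(-2u)\,(T_{-u}\otimes T_u)(\Delta(x))=(T_{-u}\otimes T_u)(\Delta^{op}(x))\,R(-2u).
\]
Now apply $\theta\otimes\Id$ and use $\theta T_{-u}=T_u\theta$. Propositions~\ref{pr:K} and~\ref{pr:int} thus provide a $\vs$-invariant series $K(u)$ that satisfies the coproduct identity and the intertwining identity.

For $\lambda\in\C^\times$, consider the $\C$-linear automorphism that multiplies $u$ by $\lambda$ and acts by $\lambda^n$ on the degree $n$ part of $Y^{gr}$. It is compatible with $\Delta$ and $\vs$, and it fixes $\cR$. By uniqueness, it fixes $K(u)$. So, the coefficient of $u^{-n}$ in $K(u)-1$ is homogeneous of degree $n$, and hence belongs to $Y^{gr}$. It is divisible by $\hbar$, so it vanishes for $n\leq0$.

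For $v\in\C$, equation~\eqref{eq:Rth} shows that $T_v(K(u))$ and $K(u+v)$ both solve the problem of Proposition~\ref{pr:K} for $\cR=R^\theta(2u+2v)$. So, they are equal. Their coefficients are polynomial in $v$, so they remain equal when $v$ is an indeterminate. It follows that
\begin{align*}
(T_z\otimes\Id)(\Delta(K(v)))&=K_2(v)R^\theta(2v+z)K_1(v+z),\\
(T_z\otimes\Id)(\Delta^{op}(K(v)))&=K_1(v+z)R^\theta(2v+z)K_2(v).
\end{align*}
Apply~\eqref{eq:Ru}, with $z$ in place of $u$, to each coefficient of $K(v)$. This gives the reflection equation with $u=v+z$.
\end{proof}

\end{document}
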